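\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\allowdisplaybreaks[2]

\title{Higher Sobolev Regularity of Geodesics\\ in the Space of K\"ahler Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{problem}{Problem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ddbar}{i\partial\overline\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
Two smooth K\"ahler potentials are always joined by a $C^{1,1}$ geodesic, which need not be $C^2$. Does its Hessian nevertheless have a definite fraction of a derivative, in an integral sense? We show that the answer depends only on the dimension. On a compact Riemann surface every such geodesic satisfies an $H^{2+s}$ estimate, with an absolute constant $s>0$. On every compact K\"ahler manifold of dimension at least two, and for every $s>0$, we construct a geodesic with smooth end points which is not in $W^{2+s,1}$.
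\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(V,\omega_0)$ be a compact connected K\"ahler manifold of complex dimension $n$, and let
\[\cH=\{\varphi\in C^\infty(V)\mid \omega_0+\ddbar\varphi>0\}.\]
Mabuchi \cite{Mabuchi} gave $\cH$ the Riemannian metric $\|\psi\|_\varphi^2=\int_V\psi^2(\omega_0+\ddbar\varphi)^n$. By Semmes \cite{Semmes} and Donaldson \cite{DonSym}, its geodesics are governed by the homogeneous complex Monge--Amp\`ere (HCMA) equation. Put $\cS=\{\tau=t+i\theta\mid 0\le t\le 1\}$ and let $\Omega_0$ be the pull-back of $\omega_0$ to $\cS\times V$.

\begin{problem}[Geodesic with Given End Points]\label{prob}
Given $\varphi_0,\varphi_1\in\cH$, find a continuous function $\Phi$ on $\cS\times V$, independent of $\theta$, such that
\[\Omega_0+\ddbar\Phi\ge0,\qquad(\Omega_0+\ddbar\Phi)^{n+1}=0,\qquad \Phi|_{t=0}=\varphi_0,\qquad \Phi|_{t=1}=\varphi_1 .\]
\end{problem}

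\begin{theorem}[Chen \cite{Chen}, B\l ocki \cite{Blocki}, Chu--Tosatti--Weinkove \cite{CTW}]\label{thm:C11}
Problem \ref{prob} has a unique solution, and it belongs to $C^{1,1}([0,1]\times V)$.
\end{theorem}

We call $\Phi$ the {\bf geodesic} joining $\varphi_0$ and $\varphi_1$. It is convex in $t$, and it is the largest bounded $\Omega_0$-plurisubharmonic function on $\cS\times V$ whose boundary values are at most $\varphi_0,\varphi_1$.

In the H\"older scale Theorem \ref{thm:C11} cannot be improved. Following Lempert--Vivas \cite{LV}, Darvas--Lempert \cite{DL} found geodesics which are not $C^2$, already on Riemann surfaces; see also \cite{Darvas}. Hu \cite{Hu} showed that on a flat torus there are arbitrarily small analytic potentials which are not joined to $0$ by a smooth non-degenerate geodesic. Recently Xiao--Yao \cite{XY} showed that the forms $\omega_0+\ddbar\Phi(t,\cdot)$ can degenerate on an open set. The estimates beyond $C^{1,1}$ that we know of require symmetry \cite{Guan} or small data \cite{CFH}. When $\cS$ is replaced by a disc, there are perturbative results \cite{DonDisc,Yao} and counterexamples \cite{RWN1,RWN2}.

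A discontinuous Hessian may well have bounded variation, so these counterexamples leave open whether there is a general higher order estimate in an integral norm. We ask for the weakest such estimate.

\begin{question}\label{question}
Given $(V,\omega_0)$, is there an $s>0$ such that the geodesic joining any two points of $\cH$ belongs to the Sobolev space $W^{2+s,1}((0,1)\times V)$?
\end{question}

{\bf\flushleft Main Result:} The answer to Question \ref{question} is ``yes'' if $n=1$ and ``no'' if $n\ge2$.

\begin{theorem}\label{thm:one}
Let $n=1$ and $s=1/500$. For all $\varphi_0,\varphi_1\in\cH$,
\[\|\Phi\|_{H^{2+s}((0,1)\times V)}+\sup_{0\le t\le 1}\|\Phi(t,\cdot)\|_{H^{2+s}(V)}\le C .\]
If the background form is chosen so that $\varphi_0=0$, then $C$ depends only on $(V,\omega_0)$, on upper bounds for $\|\varphi_1\|_{C^4}$ and $\|\Phi\|_{C^{1,1}}$, and on a positive lower bound for $\omega_0+\ddbar\varphi_1$.
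\end{theorem}

\begin{theorem}\label{thm:two}
Let $(V,\omega_0)$ be any compact K\"ahler manifold with $n\ge2$, and let $0<s<1$. There are $\varphi_0,\varphi_1\in\cH$ such that
\[\Phi(t,\cdot)\notin W^{2+s,1}(V)\quad\text{for every }t\in(0,1).\]
In particular $\Phi\notin W^{2+s,1}((0,1)\times V)$.
\end{theorem}

Theorem \ref{thm:one} rests on a one-sided bound for third derivatives at the boundary, which holds in every dimension.

\begin{theorem}\label{thm:semi}
Let $n\ge 1$ and $L=(1-t)\varphi_0+t\varphi_1$. In the charts of a fixed finite atlas of $V$, the real Hessian in the directions of $V$ satisfies
\[D^2(\Phi-L)(t,\cdot)\le C\,t(1-t).\]
Consequently $\Phi_t(0,\cdot)$ and $-\Phi_t(1,\cdot)$ are semiconcave.
\end{theorem}

\begin{remark}
The function $\Phi$ is Lipschitz in $t$ and in the end points, for the uniform norm. Interpolating with Theorem \ref{thm:one}, we see that on a Riemann surface the form $\omega_0+\ddbar\Phi(t,\cdot)$ is H\"older continuous in $t$ with values in $L^2$. It is also H\"older continuous in $\varphi_1\in C^0(V)$, as long as the bounds listed in the theorem are uniform. In Theorem \ref{thm:two}, by elliptic regularity, none of the forms $\omega_0+\ddbar\Phi(t,\cdot)$ with $0<t<1$ has bounded variation.
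\end{remark}

\begin{remark}
The exponent $1/500$ is not optimal, and we do not determine the best one. The end points in Theorem \ref{thm:two} depend on $s$. We do not know whether one pair can serve for all $s$.
\end{remark}

\begin{notation}
A subscript $t$ always denotes a derivative. We write psh for plurisubharmonic, and a function of $(t,z)$ is called psh if it is so as a function of $(\tau,z)$. The positive constants $C$ and $c$ may change from line to line.
\end{notation}

In Section \ref{sec:semi} we prove Theorem \ref{thm:semi}. We combine the second differences of Bedford--Taylor \cite{BT} with a boundary barrier. A one-sided estimate of this kind for the non-degenerate real Monge--Amp\`ere equation goes back to Caffarelli--Nirenberg--Spruck \cite{CNS}.

In Section \ref{sec:surface} we prove Theorem \ref{thm:one}. As in \cite{DonNahm,RWN1,DR}, the Legendre transform in $t$ turns the geodesic into a monotone family of obstacle problems, that is, into a Hele-Shaw flow. For planar families of this kind, smoothness of almost every free boundary is due to Monneau \cite{Monneau}; see also \cite{FRS}, and \cite{CKM} for Lipschitz bounds on hitting times. We need a quantitative statement, for two free boundaries which may touch. Our hitting times are $\Phi_t(0,\cdot)$ and $\Phi_t(1,\cdot)$, and Theorem \ref{thm:semi} gives both a quantitative Sard theorem for them and an integral bound for third derivatives over their regular values.

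In Section \ref{KurzConstruction} we prove Theorem \ref{thm:two}, by placing in a coordinate ball a solution whose Monge--Amp\`ere leaves separate exponentially. The loss of regularity comes from the competition between this rate and the decay $e^{-\pi|\theta|}$ of harmonic measure in $\cS$. The resonance in \cite{Hu} arises in this way on a single leaf, and a similar exponent appears for worm domains \cite{Barrett}. Here it occurs on a set of leaves of almost full dimension. Two elementary lemmas are postponed to Appendices \ref{app:fb} and \ref{app:lattice}.

\section{A One-Sided Estimate for Third Derivatives}\label{sec:semi}

Let $B$ be a coordinate ball, $g$ a smooth potential of $\omega_0$ near $\overline B$, and $u=g+\Phi$. Let $e$ be a real unit vector and $M$ a bound for $|D^2u|$ in the chart.

\begin{lemma}\label{lem:barrier}
Let $\Psi,q$ be continuous on $[0,1]\times\overline B$ and let $K>0$. Suppose that $\Psi\le\Phi$, that $K(g+\Psi)-q$ is psh, and that
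\[q(j,\cdot)\ge\partial_e^2(g+\varphi_j)\ \text{ for }j=0,1,\qquad q\ge M\ \text{ on }[0,1]\times\partial B .\]
Then $\partial_e^2u\le q+K(\Phi-\Psi)$ at every $(t,z)\in[0,1]\times B$ such that $\Phi(t,\cdot)$ is twice differentiable at $z$.
\end{lemma}

\begin{proof}
Put $u_\delta(t,z)=\delta^{-2}\big(u(t,z+\delta e)+u(t,z-\delta e)-2u(t,z)\big)$. The function $u+\frac{\delta^2}2u_\delta$ is an average of translates of $u$. Hence, for small $\delta$,
\begin{align*}
w&=\Big(1-\frac{K\delta^2}2\Big)\Big(u+\frac{\delta^2}2u_\delta\Big)+\frac{\delta^2}2\big(K(g+\Psi)-q\big)\\
&=u+\frac{\delta^2}2\Big[\Big(1-\frac{K\delta^2}2\Big)u_\delta-K(\Phi-\Psi)-q\Big]
\end{align*}
is psh. On the boundary of $[0,1]\times B$ the square bracket is at most $o(1)$, uniformly as $\delta\to0$. Since $u$ solves the HCMA equation, the comparison principle on $(\cS/i\Z)\times B$ gives the same bound inside. Now let $\delta\to0$.
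\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Let $\Psi=L-C_1t(1-t)$, with $C_1$ so large that $\Omega_0+\ddbar\Psi>0$ on $\cS\times V$. Then $\Psi\le\Phi\le L$. On a ball of fixed radius about any point $z_0$, take $q=\partial_e^2(g+L)+C_2|z-z_0|^2$. Lemma \ref{lem:barrier} applies if first $C_2$ and then $K$ are large, and it gives
\[\partial_e^2(\Phi-L)(t,z_0)\le KC_1t(1-t)\]
for every $t$ and almost every $z_0$. As $\Phi(t,\cdot)$ is $C^{1,1}$, this is the first assertion. For the second, divide by $t$ and let $t\to0$, or divide by $1-t$ and let $t\to1$.
\end{proof}

We will also use the following local form of the estimate.

\begin{lemma}\label{lem:frozen}
Let $\varphi_0=0$. Suppose that $|D^2\varphi_1|\le\epsilon'$ on a small coordinate ball $\overline{B_R(z_0)}$, and that $|\Phi-\lambda t|\le\epsilon$ on $[0,1]\times \overline{B_R(z_0)}$ for some $\lambda\in\R$. Then $\partial_e^2\Phi(t,z_0)\le\epsilon'+C\epsilon R^{-2}$ whenever $\Phi(t,\cdot)$ is twice differentiable at $z_0$.
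\end{lemma}

\begin{proof}
Use Lemma \ref{lem:barrier} with $\Psi=\lambda t-\epsilon$, $q=\partial_e^2g+\epsilon'+C_2R^{-2}|z-z_0|^2$ and $K=CR^{-2}$.
\end{proof}

\section{Geodesics on Riemann Surfaces}\label{sec:surface}

In this section $n=1$. Changing $\omega_0$, we assume $\varphi_0=0$, and we write $\varphi=\varphi_1$. Constants depend only on the quantities listed in Theorem \ref{thm:one}.

\begin{notation}
We use the conformal metric whose Laplacian satisfies $\omega_0+\ddbar v=(1+\Delta v)\omega_0$, with covariant derivative $\nabla$, area element $dA$ and length element $dl$. We put
\[\rho=1+\Delta\Phi,\qquad\rho_1=1+\Delta\varphi,\qquad a=\Phi_t(0,\cdot),\qquad b=\Phi_t(1,\cdot).\]
Discs $B_R(x)$, convex hulls and the derivatives $D$ refer to a fixed finite holomorphic atlas. Covering arguments are carried out chart by chart.
\end{notation}

The functions $a$ and $b$ are Lipschitz, $a\le\varphi\le b$ by convexity, and $a$ and $-b$ are semiconcave. The HCMA equation reads
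\begin{equation}\label{eq:geo}
\rho\,\Phi_{tt}=|\nabla\Phi_t|^2\quad\text{almost everywhere}.
\end{equation}

\subsection{A Conservation Law and the Legendre Transform}

Berndtsson \cite{Berndtsson} observed that the distribution of $\Phi_t$ with respect to $\rho\,dA$ does not depend on $t$. We need a localized version.

\begin{lemma}\label{lem:cons}
If $G$ is a bounded Borel function on $\R$ with compact support, $\eta\in C^\infty(V)$ and $t_1,t_2\in[0,1]$, then
\[\left|\Big[\int_V\eta\,G(\Phi_t)\rho\,dA\Big]_{t=t_1}^{t=t_2}\right|\le\|G\|_{L^1(\R)}\|\Delta\eta\|_{L^1(V)} .\]
\end{lemma}

\begin{proof}
Let $\widetilde G(\lambda)=\int_{-\infty}^\lambda G$, and suppose first that $G$ is $C^1$. The bounded vector field $(\rho,-\nabla\Phi_t)$ on $(0,1)\times V$ is divergence free. By \eqref{eq:geo}, so is its product with the Lipschitz function $G(\Phi_t)$. This says that $\partial_t(G(\Phi_t)\rho)=\Delta\widetilde G(\Phi_t)$. Since $\rho(t,\cdot)$ is weakly continuous in $t$,
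\[\Big[\int_V\eta\,G(\Phi_t)\rho\,dA\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_V\widetilde G(\Phi_t)\Delta\eta\,dA\,dt .\]
This identity extends to Borel functions by the monotone class theorem, and $|\widetilde G|\le\|G\|_{L^1}$.
\end{proof}

For $\lambda\in\R$ define
\[P_\lambda(x)=\min_{0\le t\le1}\big(\Phi(t,x)-\lambda t\big),\qquad U_\lambda=\{a<\lambda<b\}.\]
By Kiselman's minimum principle \cite{Kiselman}, $1+\Delta P_\lambda\ge0$. Moreover $P_\lambda$ is the largest function with this property below $\min(0,\varphi-\lambda)$, because any such function $v$ satisfies $v+\lambda t\le\Phi$; compare \cite{DR}. Convexity in $t$ identifies the contact sets, and balayage gives the equation outside them:
\begin{equation}\label{eq:obstacle}
\{P_\lambda=0\}=\{a\ge\lambda\},\qquad\{P_\lambda=\varphi-\lambda\}=\{b\le\lambda\},\qquad 1+\Delta P_\lambda=0\ \text{ in }U_\lambda .
\end{equation}
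As a minimum of uniformly $C^{1,1}$ functions, $P_\lambda$ is uniformly semiconcave. Together with $\Delta P_\lambda\ge-1$ this gives $|\nabla^2P_\lambda|\le C$.

A function $v\ge0$ on $V$ with $|\nabla^2v|\le C$ satisfies $|\nabla v|^2\le Cv$. Apply this at $x$ to $\varphi-\lambda-P_\lambda$ with $\lambda=a(x)$, so that $P_\lambda$ and $\nabla P_\lambda$ vanish at $x$. Apply it also to $-P_\lambda$ with $\lambda=b(x)$. We get
\begin{equation}\label{eq:gap}
\varphi-a\ge c|\nabla\varphi|^2,\qquad b-\varphi\ge c|\nabla\varphi|^2 .
\end{equation}

\subsection{Almost Critical Values}

A point is called {\bf $r$-critical} for $a$ if $a$ has a supergradient of length at most $r$ there. For $b$ we use subgradients. Let $\Sigma_r\subset\R$ consist of the values of $a$ and of $b$ at their respective $r$-critical points. It is a compact set, since the superdifferential of a semiconcave function has closed graph.

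\begin{proposition}\label{prop:sard}
For small $r>0$, the set $\Sigma_r$ is covered by $Cr^{-7/4}$ intervals of length $r^2$.
\end{proposition}

\begin{proof}
We treat $a$; the argument for $b$ is symmetric. Let $d=r^{2/3}$.

{\it Points where $\varphi-a\le d^2$.} Here $|\nabla\varphi|\le Cd$ by \eqref{eq:gap}. Cover $V$ by $Cd^{-1}$ discs of radius $d^{1/2}$. On each disc the quadratic Taylor polynomial $T$ of $\varphi$ satisfies $|\varphi-T|\le Cd^{3/2}$ and $|D\varphi-DT|\le Cd$. The subset of the disc where $|DT|\le Cd$ is convex, so $T$ oscillates on it by at most $Cd^{3/2}=Cr$. Hence the values of $a$ at these points lie in $Cd^{-1}$ intervals of length $Cr$, and so in $Cr^{-5/3}$ intervals of length $r^2$.

{\it The set $Z$ of $r$-critical points where $\varphi-a>d^2$.} Let $x\in Z$ and $r\le R\le\kappa d$, where the small constant $\kappa$ is chosen below. Semiconcavity at $x$ gives $a\le a(x)+CR^2$ on $B_R(x)$. Semiconcavity at $y\in Z\cap B_R(x)$ gives $a(y)\ge a(x)-CR^2$. By semiconcavity once more, this lower bound extends to the convex hull $H$ of $Z\cap B_R(x)$. Thus
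\begin{equation}\label{eq:hull}
a(H)\subset I=[a(x)-CR^2,a(x)+CR^2].
\end{equation}
By \eqref{eq:gap} at $x$ and Taylor's formula, $b\ge\varphi\ge a(x)+d^2/2$ on $B_{c_1d}(x)$, for some constant $c_1>0$. If $\kappa$ is small, $b$ therefore takes no value in $I$ on this disc.

Let $\eta$ be a fixed smooth function of $\log(|y-x|/R)/\log(c_1d/R)$, equal to $1$ on $B_R(x)$ and supported in $B_{c_1d}(x)$. Then $\|\Delta\eta\|_{L^1}\le C/\log(c_1/\kappa)$. Lemma \ref{lem:cons}, with $G=1_I$, $t_1=0$ and $t_2=1$, gives
\[\operatorname{Area}(H)\le\frac{CR^2}{\log(c_1/\kappa)} .\]
A planar convex set lies in a strip whose width is at most twice the square root of its area. So, given $N$, we can choose $\kappa$ such that $Z\cap B_R(x)$ lies in a strip of width $R/N$. It is then covered by $C_1N$ discs of radius $R/N$ centered in $Z$, where $C_1$ is an absolute constant.

Take $N=C_1^4$, so that $C_1N=N^{5/4}$. Start with $Cd^{-2}$ discs of radius $\kappa d$ and iterate until the radius drops below $r$. This covers $Z$ by $Cd^{-2}(d/r)^{5/4}=Cr^{-7/4}$ discs of radius $r$ centered in $Z$. We conclude by \eqref{eq:hull} with $R=r$.
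\end{proof}

\subsection{Third Derivatives over Regular Values}

We use the following theorem of Caffarelli and Kinderlehrer--Nirenberg \cite{Caf77,KN,Caf98}. Let $v\ge0$ be a $C^{1,1}$ solution of $\Delta v=\gamma\,1_{\{v>0\}}$, with $\gamma$ smooth and positive. If $\{v>0\}$ is locally the region on one side of a Lipschitz graph, then the graph is $C^\infty$, with interior estimates depending only on $\gamma$, on $\|v\|_{C^{1,1}}$ and on the Lipschitz constant.

\begin{lemma}\label{lem:regular}
For $\lambda\notin\Sigma_0$, the boundary of $U_\lambda$ is the disjoint union of the smooth curves $\Gamma^0=\{a=\lambda\}$ and $\Gamma^1=\{b=\lambda\}$, near which $a$, respectively $b$, is smooth. Let $h(\lambda,\cdot)$ be the harmonic function in $U_\lambda$ equal to $j$ on $\Gamma^j$. Then $h$ is smooth in $(\lambda,x)$ up to the boundary, and
\begin{equation}\label{eq:velocity}
|\nabla h||\nabla a|=1\ \text{ on }\Gamma^0,\qquad|\nabla h||\nabla b|=\rho_1\ \text{ on }\Gamma^1 .
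\end{equation}
The map $(\lambda,x)\mapsto(h(\lambda,x),x)$ is a diffeomorphism from $\{\lambda\notin\Sigma_0,\ x\in U_\lambda\}$ onto $\{0<t<1,\ \Phi_t\notin\Sigma_0\}$, with inverse $(t,x)\mapsto(\Phi_t(t,x),x)$.
\end{lemma}

\begin{proof}
Let $x\in\Gamma^0$. If $\varphi(x)=\lambda$, then $\varphi$ touches $a$ from above at $x$, and $\nabla\varphi(x)=0$ by \eqref{eq:gap}. This contradicts $\lambda\notin\Sigma_0$. So $b\ge\varphi>\lambda$ near $x$, and there $v=-P_\lambda$ solves $\Delta v=1_{\{v>0\}}$, with $\{v>0\}=\{a<\lambda\}$. The superdifferential of $a$ at $x$ is a compact convex set not containing $0$. Hence, for some direction $e$, the derivative $\partial_ea$ has a positive lower bound near $x$. The level sets of $a$ near $x$ are therefore uniformly Lipschitz graphs, with Lipschitz dependence on the level. The same holds for $b$ near $\Gamma^1$.

Fix $\lambda_*\notin\Sigma_0$. By the theorem just quoted, for $\lambda$ near $\lambda_*$ the boundary $\partial U_\lambda$ is the normal graph of a function $\psi(\lambda)$ over $\partial U_{\lambda_*}$. The family $\psi(\lambda)$ is bounded in $C^\infty$ and Lipschitz in $C^0$, so it is continuous in $C^\infty$. Note that $U_\lambda\neq V$, by \eqref{eq:obstacle}.

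Extend $h$ by $0$ on $\{a\ge\lambda\}$ and by $1$ on $\{b\le\lambda\}$. The quotient $(P_\lambda-P_{\lambda'})/(\lambda'-\lambda)$ is harmonic in $U_\lambda\cap U_{\lambda'}$. On the boundary of this set it differs from $h(\lambda,\cdot)$ by $O(|\lambda'-\lambda|)$, because the functions $P_\lambda$ leave their obstacles at most quadratically. Hence
\begin{equation}\label{eq:dP}
\partial_\lambda P_\lambda=-h .
\end{equation}
Now differentiate $1+\Delta P_\lambda=1_{\{a\ge\lambda\}}+\rho_11_{\{b\le\lambda\}}$ in $\lambda$, in the sense of distributions. The measure $\Delta h$ is $|\nabla h|\,dl$ on $\Gamma^0$ and $-|\nabla h|\,dl$ on $\Gamma^1$. So $\Gamma^0$ moves with normal speed $|\nabla h|$, and $\Gamma^1$ with normal speed $|\nabla h|/\rho_1$. This is an equation $\partial_\lambda\psi=\mathcal V(\psi)$, valid almost everywhere. By Schauder theory on the fixed domain $U_{\lambda_*}$, the map $\mathcal V$ is smooth from $C^{j+1,1/2}$ to $C^{j,1/2}$ for every $j\ge1$. Since $\psi$ is continuous with values in $C^\infty$, it follows by induction that it is smooth in $\lambda$. Thus $h$ is smooth.

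The speeds are positive because $a$ and $b$ are Lipschitz. So $a$ and $b$ are smooth near $\Gamma^0$ and $\Gamma^1$, and \eqref{eq:velocity} holds. The function $h_\lambda$ is harmonic in $U_\lambda$. Differentiating $h(a(x),x)=0$ and $h(b(x),x)=1$, we find
\begin{equation}\label{eq:k}
h_\lambda=|\nabla a|^{-2}\ \text{ on }\Gamma^0,\qquad h_\lambda=\rho_1|\nabla b|^{-2}\ \text{ on }\Gamma^1 ,
\end{equation}
so $h_\lambda>0$. Finally, \eqref{eq:dP} says that $t=h(\lambda,x)$ is the only point where $\Phi(t,x)-\lambda t$ is minimal. This gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:third}
For $0<r<1$ and $0<t_0<1$,
\[\int_{\{\Phi_t\notin\Sigma_r\}}\big(|\nabla_{t,x}\Phi_{tt}|+|\nabla_{t,x}\rho|\big)\,dt\,dA\le Cr^{-4},\qquad
\int_{\{\Phi_t(t_0,\cdot)\notin\Sigma_r\}}|\nabla(\rho^2)(t_0,\cdot)|\,dA\le Cr^{-4}.\]
\end{proposition}

\begin{proof}
Let $\lambda\notin\Sigma_r$ with $U_\lambda\ne\emptyset$, so that $|\lambda|\le C$. Write $k=h_\lambda$ and $m=h_{\lambda\lambda}$; both are harmonic in $U_\lambda$. By \eqref{eq:k}, $k\ge c$. From $\Phi_t(h,x)=\lambda$ and \eqref{eq:geo},
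\begin{equation}\label{eq:formulas}
\Phi_{tt}=\frac1k,\qquad\nabla\Phi_t=-\frac{\nabla h}k,\qquad\rho=\frac{|\nabla h|^2}k .
\end{equation}
In particular $|\nabla h|^2\le Ck$. In the coordinates $(\lambda,x)$ we have $dt\,dA=k\,d\lambda\,dA$ and $\partial_t=k^{-1}\partial_\lambda$, and the gradient at fixed $t$ is $\nabla-k^{-1}\nabla h\,\partial_\lambda$. Differentiating \eqref{eq:formulas} gives
\begin{equation}\label{eq:pointwise}
k\big(|\nabla_{t,x}\Phi_{tt}|+|\nabla_{t,x}\rho|\big)\le C\big(|m|+|\nabla k|+|\nabla h||\nabla^2h|\big).
\end{equation}

{\it Boundary values.} Let $\Theta=1+|\nabla^2a|$ on $\Gamma^0$ and $\Theta=1+|\nabla^2b|$ on $\Gamma^1$, and put
\[E(\lambda)=\int_{\partial U_\lambda}\Theta\,|\nabla h|\,dl .\]
By Theorem \ref{thm:semi}, the Hessians of $a$ and $b$ are measures of bounded total variation. So \eqref{eq:velocity} and the coarea formula give
\begin{equation}\label{eq:E}
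\int_{\R\setminus\Sigma_0}E(\lambda)\,d\lambda\le C .
\end{equation}
Differentiating $k(a(x),x)=|\nabla a|^{-2}$ once and $h(a(x),x)=0$ twice, we get on $\Gamma^0$
\begin{align*}
\nabla k+m\nabla a&=\nabla(|\nabla a|^{-2}),\\
\nabla^2h+\nabla k\otimes\nabla a+\nabla a\otimes\nabla k+m\,\nabla a\otimes\nabla a+k\nabla^2a&=0 .
\end{align*}
Since $\Delta h=0$, these imply $m|\nabla a|^2=2\nabla a\cdot\nabla(|\nabla a|^{-2})+k\Delta a$. The computation on $\Gamma^1$ is the same, with additional terms containing $\nabla\rho_1$. Hence on $\partial U_\lambda$
\begin{equation}\label{eq:bdry}
c\le|\nabla h|\le Cr^{-1},\quad|m|\le C\Theta|\nabla h|^4,\quad|\nabla k|\le C\Theta|\nabla h|^3,\quad|\nabla^2h|\le C\Theta|\nabla h|^2 .
\end{equation}

{\it Integrals over $U_\lambda$.} Let $w=P_\lambda+(\lambda-\varphi)h+Kh(1-h)$. On $\partial U_\lambda$ we have $w=0$ and $|\nabla w|\le C|\nabla h|$. For a large constant $K$,
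\[\Delta w=-(1-h)-h\rho_1-2\nabla\varphi\cdot\nabla h-2K|\nabla h|^2\le-c ,\]
so $w\ge0$. Green's formula for $w$ and the subharmonic function $\sqrt{1+m^2}$ gives
\[\int_{U_\lambda}(1+|m|)\,dA\le C\int_{\partial U_\lambda}(1+|m|)|\nabla h|\,dl\le Cr^{-4}E .\]
Integrating by parts, and using Bochner's formula for the last inequality, we also have
\begin{gather*}
\int_{U_\lambda}|\nabla h|^2dA\le E,\qquad\int_{U_\lambda}|\nabla k|^2dA\le\int_{\partial U_\lambda}k|\nabla k|\,dl\le Cr^{-4}E,\\
\int_{U_\lambda}|\nabla^2h|^2dA\le\int_{\partial U_\lambda}|\nabla h||\nabla^2h|\,dl+C\int_{U_\lambda}|\nabla h|^2dA\le Cr^{-2}E .
\end{gather*}
So the right side of \eqref{eq:pointwise} has integral at most $Cr^{-4}E(\lambda)$ over $U_\lambda$. With \eqref{eq:E} this proves the first estimate.

{\it Integrals over level curves.} Let $F=|m|+|\nabla k|+|\nabla^2h|$. Commuting covariant derivatives and using Kato's inequality, we get $\Delta F\ge-C(F+|\nabla h|)$ weakly. The function $\min\{(1-t_0)h,\,t_0(1-h)\}$ takes values in $[0,1]$ and vanishes on $\partial U_\lambda$. Its Laplacian in $U_\lambda$ is the measure $-|\nabla h|\,dl$ on $\{h=t_0\}$. Green's formula and the bounds above give
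\[\int_{\{h=t_0\}}F|\nabla h|\,dl\le\int_{\partial U_\lambda}F|\nabla h|\,dl+C\int_{U_\lambda}(F+|\nabla h|)\,dA\le Cr^{-4}E .\]
The curves $\{h(\lambda,\cdot)=t_0\}$ are the level sets of $\Phi_t(t_0,\cdot)$. By \eqref{eq:formulas} and \eqref{eq:pointwise}, on the slice $t=t_0$ we have
\[|\nabla(\rho^2)|=2|\nabla\Phi_t||\nabla h||\nabla\rho|\le C|\nabla\Phi_t|\,|\nabla h|\,F .\]
The second estimate now follows from the coarea formula and \eqref{eq:E}.
\end{proof}

\subsection{Separated and Frozen Points}

The set $\{\Phi_t\in\Sigma_r\}$ need not have small mass for $\rho\,dA$, for example when $\varphi$ is constant on an open set. To deal with this, let $\sigma>0$ be small. We say that $x\in V$ is
\begin{itemize}
\item {\bf separated} if, for some $\lambda$, we have $a<\lambda\le b$ on $B_{\sigma^7}(x)$;
\item {\bf frozen} if, for some $\lambda$ and all $t$, we have $|\Phi-\lambda t|\le C\sigma^9$ and $|D^2\varphi|\le C\sigma^3$ on $B_{\sigma^4}(x)$.
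\end{itemize}
The constant in the second definition is fixed by the next proof.

\begin{lemma}\label{lem:types}
The points which are neither separated nor frozen lie in a set of area at most $C\sigma$.
\end{lemma}

\begin{proof}
Let $K$ be a large constant. Suppose $\nu=|D\varphi(x)|\ge K\sigma^7$. On $B_{\sigma^7}(x)$ we then have $|D\varphi|\ge\nu/2$ and $|\varphi-\varphi(x)|\le2\nu^2/K$. By \eqref{eq:gap}, $x$ is separated, with $\lambda=\varphi(x)$.

Cover $V$ by $C\sigma^{-6}$ discs $B$ of radius $\sigma^3$. It suffices to show that the exceptional points in each $B$ have area at most $C\sigma^7$.

If $|D^2\varphi|\ge K\sigma^3$ at the center of $B$, then $|\partial_j\partial_l\varphi|\ge\sigma^3$ on $B$ for some $j,l$. The set $\{|\partial_l\varphi|<K\sigma^7\}$ meets each chord of $B$ in the $j$-th direction in length at most $C\sigma^4$. So its area in $B$ is at most $C\sigma^7$.

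Otherwise $|D^2\varphi|\le C\sigma^3$ on the concentric disc $4B$. We may assume that $|D\varphi|<K\sigma^7$ somewhere in $B$. Then $\lambda<\varphi\le\lambda+C\sigma^9$ on $4B$, for some $\lambda$. In particular $b>\lambda$ on $4B$, and there $v=-P_\lambda$ solves $\Delta v=1$ on $\{v>0\}=\{a<\lambda\}$. By Lemma \ref{lem:fb}, after rescaling, the points of $B$ within distance $\sigma^4$ of $\partial\{v>0\}$ have area at most $C\sigma^7$. Let $x$ be any other point of $B$. If $a<\lambda$ on $B_{\sigma^4}(x)$, then $x$ is separated. If not, then $a\ge\lambda$ on all of this disc. There $\lambda t\le at\le\Phi\le t\varphi\le\lambda t+C\sigma^9$, so $x$ is frozen.
\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}

Let $\sigma$ be small and $r=\sigma^{60}$. Put
\[\chi(\lambda)=\min\{1,\ r^{-2}\operatorname{dist}(\lambda,\Sigma_r)\},\qquad G=1-\chi .\]
By Proposition \ref{prop:sard}, $\|G\|_{L^1}\le Cr^{1/4}=C\sigma^{15}$. The function $\chi(\Phi_t)$ has Lipschitz constant at most $Cr^{-2}$ and vanishes where $\Phi_t\in\Sigma_r$. By Proposition \ref{prop:third}, the functions $\chi(\Phi_t)\Phi_{tt}$ and $\chi(\Phi_t)\rho^2$ have norm at most $C\sigma^{-240}$ in $W^{1,1}((0,1)\times V)$. The second one has the same bound on every slice $\{t\}\times V$, $0<t<1$.

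For every $x$, the substitution $\lambda=\Phi_t$ gives
\begin{equation}\label{eq:err1}
\int_0^1|\Phi_{tt}-\chi(\Phi_t)\Phi_{tt}|\,dt\le\|G\|_{L^1}\le C\sigma .
\end{equation}

Next we approximate $\rho^2$ on a fixed slice. Let $x$ be separated, with value $\lambda$. Take $\eta\ge0$ supported in $B_{\sigma^7}(x)$, equal to $1$ on the disc of half the radius, with $\|\Delta\eta\|_{L^1}\le C$. Apply Lemma \ref{lem:cons} to $G1_{[\lambda,\infty)}$ between the times $0$ and $t$, and to $G1_{(-\infty,\lambda)}$ between $t$ and $1$. The terms at the times $0$ and $1$ vanish, so $\int\eta\,G(\Phi_t)\rho\,dA\le C\sigma^{15}$. The separated points are covered by $C\sigma^{-14}$ of these smaller discs. On their union $\mathcal A$,
\begin{equation}\label{eq:err2}
\int_{\mathcal A}G(\Phi_t)\rho\,dA\le C\sigma .
\end{equation}

Let $x$ be frozen. Lemma \ref{lem:frozen} gives $\Delta\Phi\le C\sigma$ almost everywhere on $B_{\sigma^4/2}(x)$. Take $0\le\eta\le1$ supported in this disc, equal to $1$ on $B_{\sigma^4/4}(x)$, with $\|\Delta\eta\|_{L^1}\le C$. Then
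\[\int\eta|\Delta\Phi|\,dA=2\int\eta(\Delta\Phi)_+\,dA-\int(\Phi-\lambda t)\Delta\eta\,dA\le C\sigma^9 .\]
The frozen points are covered by $C\sigma^{-8}$ of the discs $B_{\sigma^4/4}(x)$. Their union $\mathcal F$ does not depend on $t$, has perimeter at most $C\sigma^{-4}$, and satisfies
\begin{equation}\label{eq:err3}
\int_{\mathcal F}|\rho-1|\,dA\le C\sigma .
\end{equation}

Consider the function equal to $1$ on $\mathcal F$ and to $\chi(\Phi_t)\rho^2$ elsewhere. Its total variation is at most $C\sigma^{-240}$, on each slice and on $(0,1)\times V$. By Lemma \ref{lem:types}, \eqref{eq:err2} and \eqref{eq:err3}, its $L^1$ distance to $\rho^2$ on each slice is at most $C\sigma$.

Let $Y$ be $\Phi_{tt}$ or $\rho^2$ on $(0,1)\times V$, extended by zero in $t$, or $\rho^2$ on a slice. For a small translation $y$ in a chart, we have shown that
\[\|Y(\cdot+y)-Y\|_{L^1}\le C(\sigma+|y|\sigma^{-240}).\]
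The choice $\sigma=|y|^{1/241}$ bounds this by $C|y|^{1/241}$. Now $\Phi_{tt}$ is bounded, and $|\rho-\rho'|^2\le|\rho^2-\rho'^2|$ for non-negative numbers $\rho,\rho'$. So translation by $y$ changes $\Phi_{tt}$ and $\rho$ by at most $C|y|^{1/482}$ in $L^2$. As $s<1/482$, both are bounded in $H^s((0,1)\times V)$, and $\rho(t,\cdot)$ is bounded in $H^s(V)$ uniformly in $t$. The theorem follows from elliptic regularity for the equation $\Delta\Phi(t,\cdot)=\rho-1$ on $V$, and for the Dirichlet problem
\[(\partial_t^2+\Delta)(\Phi-t\varphi)=\Phi_{tt}+\rho-1-t\Delta\varphi,\qquad(\Phi-t\varphi)|_{t=0,1}=0 .\]
This completes the proof. \qed

\section{Construction in Higher Dimensions}\label{KurzConstruction}

In this section $n\ge2$, and the notation of Section \ref{sec:surface} is no longer used. Given $s$, we fix $\beta\in(0,\pi)$ and $\delta>0$ with
\begin{equation}\label{eq:alpha}
2<\alpha:=\frac{2\pi}\beta<2+s-\delta .
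\end{equation}

\subsection{The Model Solution}

Let $\Lambda=\{(j+l\sqrt2,\ j-l\sqrt2)\mid j,l\in\Z\}\subset\R^2$ and $\Lambda'=\frac12\Lambda$. Both lattices are invariant under $A(x_1,x_2)=(\mu x_1,\mu^{-1}x_2)$, where $\mu=3+2\sqrt2$, and
\begin{equation}\label{eq:norm}
|\ell_1\ell_2|\ge\tfrac14\quad\text{for }\ell\in\Lambda'\setminus\{0\}.
\end{equation}
For $\zeta=\xi+i\eta$ with $|\eta|<\pi/2$, the real linear map
\[x\mapsto w(\zeta,x)=e^{\zeta/2}x_1+ie^{-\zeta/2}x_2\]
from $\R^2$ to $\C$ has determinant $\cos\eta>0$. We use $(\zeta,w)$ as holomorphic coordinates and regard $x$ as a function of them. The level sets of $x$ are complex curves. With $T=2\log\mu$ we have $w(\zeta+T,x)=w(\zeta,Ax)$, so the lattice $\Lambda_\zeta=w(\zeta,\Lambda)$ is $T$-periodic in $\zeta$.

For $y\in\R^2$ put
\[Q_y(\xi,x)=e^{\xi}(x_1-y_1)^2+e^{-\xi}(x_2-y_2)^2,\qquad q_y=Q_y\cos\eta .\]
Since $x_1\re e^\zeta=\re(e^{\zeta/2}w)$ and $x_2\re e^{-\zeta}=\im(e^{-\zeta/2}w)$, the difference $q_0-q_y$ is pluriharmonic, and
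\[q_0=\frac{(\re e^{\zeta/2}w)^2}{\re e^\zeta}+\frac{(\im e^{-\zeta/2}w)^2}{\re e^{-\zeta}} .\]
This is a convex function of pluriharmonic functions, so it is psh. It is harmonic on the level sets of $x$, and $\partial_w\partial_{\bar w}q_0=1/\cos\eta$. Therefore $\ddbar q_y=2\,dx_1\wedge dx_2$ for every $y$. Up to a constant, this is the semi-flat or Betti form of the family of elliptic curves $\C/\Lambda_\zeta$; see for example \cite{CGHX}.

To fit the model into $\C^2$ we divide by $w\mapsto-w$. Let $\wp_\zeta$ be the Weierstrass function of $\Lambda_\zeta$, and define
\[G(\zeta,X)=\frac1\pi\int_{\R^2/\Lambda}\log\big|X-\wp_\zeta(w(\zeta,y))\big|\,dy,\qquad X\in\C .\]
Up to normalization, this is the Green function of the associated Latt\`es maps. It is psh and $T$-periodic in $\zeta$. By the Poincar\'e--Lelong formula, $\ddbar\,G(\zeta,\wp_\zeta(w))=2\,dx_1\wedge dx_2$ where $w\notin\Lambda_\zeta$. Thus
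\begin{equation}\label{eq:Gq}
G(\zeta,\wp_\zeta(w))-q_y\ \text{ is pluriharmonic on }\{w\notin\Lambda_\zeta\},\text{ for every }y .
\end{equation}
In particular $G$ is continuous. It is smooth outside the branch curve, which is the image of $\{x\in\Lambda'\setminus\Lambda\}$.

Write $z=(Z,X,z')\in\C\times\C\times\C^{n-2}$, and consider the map
\begin{equation}\label{eq:cover}
(\zeta,w,z')\mapsto\big(e^{-2\pi i\zeta/T},\ \wp_\zeta(w),\ z'\big),\qquad w\notin\Lambda_\zeta .
\end{equation}
It is the quotient map for the group $\mathcal G$ generated by $\zeta\mapsto\zeta+T$, $w\mapsto-w$ and the translations of $w$ by $\Lambda_\zeta$. Let
\[p=\frac T{2\pi}\log|Z|-\beta\Big(t-\frac12\Big)=\eta-\beta\Big(t-\frac12\Big),\]
a pluriharmonic function of $(\tau,Z)$. On the set $|p|<(\pi-\beta)/2$, where $|\eta|<\pi/2$, our model is
\[M=p^2+G(\zeta,X)+|z'|^2 .\]
It is continuous and psh in $(\tau,z)$. For fixed $t$ its pull-back by \eqref{eq:cover} is smooth and strictly psh. Hence $M(t,\cdot)-c|z|^2$ is locally psh for some $c>0$, first off the branch curve and then, by continuity, across it. So $M(t,\cdot)$ is strictly psh.

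We call the holomorphic curves
\begin{equation}\label{eq:leaf}
\zeta=\zeta(\tau)=\zeta_0+i\beta(\tau-t_0),\qquad x=y,\qquad z'=z_0'
\end{equation}
{\bf leaves}. Along a leaf $p$ is constant and $\xi=\re\zeta_0-\beta\theta$. To the leaf \eqref{eq:leaf} we attach the function
\[E=\tfrac12|\zeta-\zeta(\tau)|^2+q_y+|z'-z_0'|^2\ge0,\]
which vanishes on it. By \eqref{eq:Gq},
\begin{equation}\label{eq:well}
M-E\ \text{ is pluriharmonic in }(\tau,\zeta,w,z').
\end{equation}
In particular $M$ is harmonic along leaves.

\subsection{The End Points}

Fix a small closed square $S_0\subset\R^2\setminus\Lambda'$, with sides parallel to the axes, such that $x\mapsto\pm x+\Lambda$ is injective near $S_0$. By Lemma \ref{lem:lattice}(2) there is $\varrho\in(0,\frac14]$ such that the set
\begin{equation}\label{eq:Y}
Y=\big\{y\in S_0\ \big|\ |y_1-\ell_1||y_2-\ell_2|\ge\varrho^2\text{ for all }\ell\in\Lambda'\big\}
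\end{equation}
contains, for every small $r$, at least $cr^{\delta-2}$ points at mutual distances at least $2r$. Decreasing $\varrho$, we may also assume that $Q_\ell(\xi,x)\ge\varrho^2$ for all $\ell\in\Lambda'$ when $|\xi|\le1$ and $x$ is near $S_0$.

Choose $c_0>0$ such that $e^p-1-p\le3c_0$ implies $|p|\le(\pi-\beta)/4$. Choose $\delta_1>0$ such that $e^p-1-p+|z'|^2\le c_0/2$ for $|p|,|z'|\le\delta_1$. Let $F,H\subset[0,1]\times\C^n$ be the images under \eqref{eq:cover} of the sets
\begin{align*}
F:&\quad|p|,|z'|\le\delta_1,\quad Q_\ell\ge\varrho^2\ \text{ for all }\ell\in\Lambda';\\
H:&\quad|p|,|z'|\le\delta_1,\quad Q_\ell\le\varrho^2/4\ \text{ for some }\ell\in\Lambda'\setminus\Lambda .
\end{align*}
These conditions are $\mathcal G$-invariant. By \eqref{eq:norm}, $\sqrt{Q_\ell}+\sqrt{Q_{\ell'}}\ge1/\sqrt2$ for distinct $\ell,\ell'\in\Lambda'$. So both sets stay away from the poles of $\wp_\zeta$. Hence $F$ and $H$ are compact and disjoint, and $F$ avoids the branch curve.

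We extend the model to $V$ by taking two maxima. Let
\[W=e^p-1-p+\epsilon_1|X|^2+|z'|^2,\qquad N=|z|^2+K(W+p-2c_0),\]
where $\epsilon_1>0$ is so small that $F\cup H\subset\{W<c_0\}$. The function $N$ extends continuously to $Z=0$. It is psh on $\cS\times\C^n$, and strictly psh for fixed $t$. The set $\{W\le3c_0\}$ is compact in $[0,1]\times\C^n$. Hence, for large $K$,
\begin{equation}\label{eq:glue}
N<M+Kp\ \text{ on }\{W\le c_0\},\qquad N>M+Kp+1\ \text{ on }\{W=3c_0\}.
\end{equation}
Define $\Psi_0=\max(M+Kp,N)$ on $\{W\le3c_0\}$ and $\Psi_0=N$ elsewhere.

Take a chart of $V$ and a local potential $g$ of $\omega_0$ with a strict minimum at the origin. After a dilation of the coordinates, the chart contains a closed ball $\overline B$ such that $\{W\le3c_0\}\subset[0,1]\times B$ and
\[\max_{\{W\le3c_0\}}g<c_1<\min_{\partial B}g\]
for some $c_1$. For small $\epsilon>0$ we have $c_1+\epsilon\Psi_0>g$ on $\{W\le3c_0\}$, and $c_1+\epsilon\Psi_0<g$ near $\partial B$. Put
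\begin{equation}\label{eq:Psi}
\Psi=\max(c_1+\epsilon\Psi_0,\ g)-g\ \text{ on }B,\qquad\Psi=0\ \text{ on }V\setminus B .
\end{equation}
Then $\Psi$ is continuous and $\Omega_0$-psh, and each $\Psi(t,\cdot)$ is strictly $\omega_0$-psh. Near $F\cup H$ we have $g+\Psi=c_1+\epsilon(M+Kp)$.

It remains to smooth the boundary values. Let $j\in\{0,1\}$, and let $F_j,H_j\subset V$ be the slices of $F,H$ at $t=j$. Choose a smooth function $\chi$ on $V$ which equals $-1$ near $F_j$, and equals $1$ near $H_j$ and near the singular support of $\Psi(j,\cdot)$. For small $\epsilon_2>0$ the function $\Psi(j,\cdot)+2\epsilon_2\chi$ is continuous and strictly $\omega_0$-psh. By Richberg's theorem \cite{Richberg}, some element of $\cH$ is at uniform distance less than $\epsilon_2$ from it. Let $\varphi_j$ be the regularized maximum of this element and $\Psi(j,\cdot)$, with a small regularization parameter. Then $\varphi_j\in\cH$, and
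\begin{equation}\label{eq:ends}
\varphi_j\ge\Psi(j,\cdot)\ \text{ on }V,\qquad\varphi_j=\Psi(j,\cdot)\ \text{ on }F_j,\qquad\varphi_j\ge\Psi(j,\cdot)+\epsilon_2\ \text{ on }H_j .
\end{equation}
These are the end points of Theorem \ref{thm:two}. Let $\Phi$ be their geodesic, and put $f=\Phi-\Psi\ge0$.

\subsection{Estimates along Leaves}

Fix $t_0\in(0,1)$. From now on, constants may depend on $t_0$ and on all the choices made above. The variables $(\xi,p,x,z')$, with $|\xi|<1$, $|p|,|z'|<\delta_1/2$ and $x$ near $S_0$, are smooth coordinates on an open set $O\subset\{t_0\}\times V$. We have $O\subset F$, so $\Psi$ is smooth there. Through each point of $O$ passes a leaf \eqref{eq:leaf}, at $\tau=t_0$.

\begin{lemma}\label{lem:upper}
If $r$ is small, then $f\le Cr^\alpha$ at every point of $O$ with $\operatorname{dist}(x,Y)\le r$.
\end{lemma}

\begin{proof}
For $y\in Y$ and $\ell\in\Lambda'$ we have $Q_\ell(\xi,y)\ge2\varrho^2$ for all $\xi$. If $|x-y|\le r$, then
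\[\sqrt{Q_\ell(\xi,x)}\ge\sqrt2\varrho-re^{|\xi|/2}\ge\varrho\qquad\text{as long as }e^{|\xi|/2}\le\frac\varrho{3r}.\]
So the leaf through our point stays in $F$ over the rectangle $0\le t\le1$, $|\theta|\le\Theta$, where $\Theta=\frac2\beta\log\frac1r-C$. On this part of the leaf $g+\Psi$ is harmonic, so $f$ is subharmonic. It is bounded, and by \eqref{eq:ends} it vanishes for $t=0$ and $t=1$. The other two sides of the rectangle have harmonic measure at most $Ce^{-\pi\Theta}\le Cr^\alpha$ at $\tau=t_0$.
\end{proof}

\begin{lemma}\label{lem:lower}
Consider a point of $O$ with $x=y$. Suppose that $Q_\ell(\xi_*,y)\le\varrho^2/200$ for some $\ell\in\Lambda'\setminus\Lambda$ and some $\xi_*\ge0$. Then $f\ge ce^{-\pi\xi_*/\beta}$ at this point.
\end{lemma}

\begin{proof}
Take the leaf through the point, with its function $E$, and let
\[J=\{\tau=1+i\theta\mid|\re\zeta(\tau)-\xi_*|\le1\}.\]
Let $v(\tau)$ be a harmonic function on $\cS$, continuous up to the boundary, with $0\le v\le1$, $v=0$ on $\partial\cS\setminus J$, and $v=1$ on the middle half of $J$. The interval $J$ has length $2/\beta$ and lies in $|\theta|\le(\xi_*+2)/\beta$. So the Poisson formula for the strip gives $v(t_0)\ge ce^{-\pi\xi_*/\beta}$.

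Let $0<\kappa\le\min(1,\epsilon_2/\epsilon)$ be a small constant. If $\tau\in J$ and $E<\kappa$, then $|p|,|z'|\le\delta_1$ and $|\xi-\xi_*|\le2$, and
\[\sqrt{Q_\ell(\xi,x)}\le e\sqrt{Q_\ell(\xi_*,y)}+\sqrt{Q_y(\xi,x)}\le\frac\varrho5+C\sqrt\kappa\le\frac\varrho2 .\]
Thus such points are mapped into $H_1$. The choice of $\kappa$ does not depend on the leaf or on $\xi_*$.

By \eqref{eq:well}, the function $M+\max(0,\kappa v-E)$ is psh, and so are its translates by $\mathcal G$. The translates of $\{E<\kappa\}$ form a locally finite family. Therefore
\[\widetilde M=M+\sup_{\gamma\in\mathcal G}\max(0,\ \kappa v-E\circ\gamma)\]
is continuous, psh and $\mathcal G$-invariant. It descends to a continuous psh function of $(\tau,z)$, with $M\le\widetilde M\le M+\kappa$.

Because of the margin $1$ in \eqref{eq:glue}, we may replace $M$ by $\widetilde M$ in the definition of $\Psi_0$ and in \eqref{eq:Psi}. We obtain an $\Omega_0$-psh function $\widetilde\Psi$ on $\cS\times V$ with $\Psi\le\widetilde\Psi\le\Psi+\epsilon\kappa$. On $\partial\cS\times V$ it differs from $\Psi$ only in $J\times H_1$. By \eqref{eq:ends} its boundary values are at most $\varphi_0,\varphi_1$, and so $\widetilde\Psi\le\Phi$. At the given point $E=0$, and we get $f\ge\epsilon\kappa v(t_0)$.
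\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

We work in the coordinates of $O$. Let $\mathcal Y\subset O$ be the compact set where $x\in Y$, $|\xi|\le1/2$ and $|p|,|z'|\le\delta_1/4$. Let $B_r$ be a ball of small radius $r$ centered at a point of $\mathcal Y$, and let $y$ be the $x$-coordinate of its center. We claim that
\begin{equation}\label{eq:twosided}
0\le f\le Cr^\alpha\ \text{ on }B_r,\qquad\int_{B_r}f\ge cr^{2n+\alpha}.
\end{equation}
The upper bound is Lemma \ref{lem:upper}. For the lower bound, Lemma \ref{lem:lattice}(1) gives $\ell\in\Lambda'\setminus\Lambda$ with $|\ell_1-y_1|\le r/2$ and $|\ell_2-y_2|\le C_0/(2r)$. Put $C_1=20C_0/\varrho$ and define $\xi_*$ by $e^{\xi_*/2}=C_1/r$. If $x$ is within distance $\varrho r/(20C_1)$ of $(\ell_1,y_2)$, then both terms of $Q_\ell(\xi_*,x)$ are at most $(\varrho/20)^2$. By Lemma \ref{lem:lower}, $f\ge cr^\alpha$ at all points with such an $x$. These points fill a fixed fraction of $B_r$, which proves \eqref{eq:twosided}.

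Next we show that, for every polynomial $P$ of degree at most $2$,
\begin{equation}\label{eq:poly}
\int_{B_r}|f-P|\ge cr^{2n+\alpha}.
\end{equation}
Write the left side as $\nu r^{2n+\alpha}$. For $0<\vartheta<1$, equivalence of norms on quadratic polynomials gives $\int_{B_{\vartheta r}}|P|\ge c'\vartheta^{2n+2}\int_{B_r}|P|$. Using \eqref{eq:twosided} for $B_r$ and for $B_{\vartheta r}$, we get
\[c'\vartheta^{2n+2}(c-\nu)\le C\vartheta^{2n+\alpha}+\nu .\]
Since $\alpha>2$, a small fixed $\vartheta$ yields a positive lower bound for $\nu$. This proves \eqref{eq:poly}.

Suppose that $\Phi(t_0,\cdot)\in W^{2+s,1}(V)$. Then $f\in W^{2+s,1}$ near $\mathcal Y$. By the Poincar\'e inequality,
\[\inf_P\int_{B_r}|f-P|\le Cr^{2+s}\int_{B_r}\!\int_{B_r}\frac{|D^2f(u)-D^2f(u')|}{|u-u'|^{2n+s}}\,du\,du' .\]
By the choice of $Y$, there are at least $cr^{\delta-2n}$ disjoint balls of radius $r$ centered in $\mathcal Y$. Summing over them and using \eqref{eq:poly}, we obtain $cr^{\alpha+\delta}\le Cr^{2+s}$ for all small $r$. This contradicts \eqref{eq:alpha}.

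So $\Phi(t_0,\cdot)\notin W^{2+s,1}(V)$ for every $t_0\in(0,1)$. The last assertion of the theorem follows, because almost every slice of a function in $W^{2+s,1}((0,1)\times V)$ lies in $W^{2+s,1}(V)$. \qed

\appendix

\section{Neighborhoods of a Free Boundary}\label{app:fb}

The following estimate is due to Caffarelli; see \cite{Caf98}. We recall the proof, since we use it with a variable right hand side. Here $\Delta$ is the Euclidean Laplacian.

\begin{lemma}\label{lem:fb}
Let $v\ge0$ be a $C^{1,1}$ function on $B_4\subset\R^2$ with $|D^2v|\le C$. Suppose that $\Delta v=\gamma$ on $\{v>0\}$, where $\gamma$ is smooth, $\gamma\ge c$ and $\|\gamma\|_{C^1}\le C$. Then, for small $\sigma$, the points of $B_1$ within distance $\sigma$ of $\partial\{v>0\}$ have area at most $C\sigma$.
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff function in $B_4$, equal to $1$ on $B_3$, and let $T_\epsilon$ be the truncation at $\pm\epsilon$. The Lipschitz function $\eta^2T_\epsilon(\partial_jv)$ vanishes outside $\{v>0\}$. Testing the equation $\Delta\partial_jv=\partial_j\gamma$ against it gives
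\[\int_{B_3\cap\{v>0,\ |\partial_jv|<\epsilon\}}|D\partial_jv|^2\le C\epsilon .\]
Since $|D^2v|\ge c$ on $\{v>0\}$, the set $B_3\cap\{v>0,\ |Dv|<\epsilon\}$ has area at most $C\epsilon$.

Let $x\in B_2\cap\partial\{v>0\}$. Then $|Dv|\le C\sigma$ on $B_{2\sigma}(x)$. For $x'$ near $x$ with $v(x')>0$, apply the maximum principle to $v-c|\cdot-x'|^2/4$ in $B_\sigma(x')\cap\{v>0\}$. Letting $x'\to x$, we get $\sup_{B_\sigma(x)}v\ge c\sigma^2/4$. So $B_{2\sigma}(x)\cap\{v>0\}$ contains a disc of radius $c\sigma$. Taking $\epsilon=C\sigma$, we see that at most $C/\sigma$ of the discs $B_{2\sigma}(x)$ can be disjoint. The lemma follows.
\end{proof}

\section{Two Properties of the Lattice}\label{app:lattice}

The second part of the next lemma is proved by the classical Cantor construction for inhomogeneous minima of indefinite binary quadratic forms; compare \cite{Davenport}.

\begin{lemma}\label{lem:lattice}
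(1) There is $C_0\ge1$ such that every closed rectangle of area $C_0$ with sides parallel to the axes contains a point of $\Lambda'\setminus\Lambda$.

(2) Given $S_0$ and $\delta>0$, there are $\varrho,c>0$ such that the set $Y$ in \eqref{eq:Y} contains, for every small $r$, at least $cr^{\delta-2}$ points at mutual distances at least $2r$.
\end{lemma}

\begin{proof}
(1) The map $A$ preserves $\Lambda'\setminus\Lambda$. A suitable power of $A$ maps the rectangle to one whose sides are both at least $\sqrt{C_0/\mu}$. For large $C_0$, such a rectangle meets every coset of $\Lambda$.

(2) Let $S_0$ have side $r_0$ and center $x^*$, and put $\|\ell\|=\max_l|\ell_l-x_l^*|$. Since $S_0$ is disjoint from $\Lambda'$, we have $\max_l|y_l-\ell_l|\ge c\|\ell\|$ for $y\in S_0$ and $\ell\in\Lambda'$. Fix an integer $N\ge4$ with $(N-3)^2\ge N^{2-\delta}$. Fix $\epsilon>0$ with $\epsilon<\min_{\Lambda'}\|\ell\|$ and $6r_0\epsilon N<1/4$. For $j\ge1$, we say that $\ell\in\Lambda'$ has class $j$ if $\epsilon N^{j-1}<\|\ell\|\le\epsilon N^j$.

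We choose squares inductively, starting from $S_0$ in generation $0$. Let $S$ be a square of generation $j-1$, with side $r=r_0N^{1-j}$. Suppose that the vertical lines through two points of class $j$ both pass within distance $r$ of $S$. The coordinates of the difference of these points have a product of absolute value at most $3r\cdot2\epsilon N^j<1/4$. By \eqref{eq:norm} the two points coincide. The same holds for horizontal lines.

Divide $S$ into $N^2$ equal squares. After discarding three columns and three rows, we are left with $(N-3)^2$ squares on which $\min_l|y_l-\ell_l|\ge r_0N^{-j}$ for all $\ell$ of class $j$. These belong to generation $j$.

If $y$ lies in a square of every generation and $\ell$ has class $j$, then
\[|y_1-\ell_1||y_2-\ell_2|\ge r_0N^{-j}\cdot c\epsilon N^{j-1}=\frac{c\epsilon r_0}N=:\varrho^2 .\]
So $Y$ meets each of the $(N-3)^{2j}\ge N^{(2-\delta)j}$ squares of generation $j$. These squares have side $r_0N^{-j}$ and disjoint interiors, and the assertion follows.
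\end{proof}

\end{document}
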